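# The Lovász conjecture holds for vertex-transitive graphs of polylogarithmic degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every sufficiently large connected vertex-transitive graph with $n$ vertices and degree at least $(\log n)^{400}$ has a Hamilton cycle. In fact it is Hamilton-connected, or Hamilton-laceable if it is bipartite. Hamiltonicity was previously known for degree $\Omega(n)$, and for degree $n^{1-c}$ in the case of Cayley graphs.

## 1. Introduction

Lovász asked in 1969 whether every connected vertex-transitive graph has a Hamilton path. A stronger conjecture, attributed to Thomassen, says that all sufficiently large such graphs have a Hamilton cycle. For graphs with $n$ vertices and degree $d$, the best previous general results are as follows.

**Hamilton cycles.** Christofides, Hladký and Máthé [8] proved Hamiltonicity when $d\ge\varepsilon n$ and $n$ is large. For Cayley graphs, Bedert, Draganić, Müyesser and Pavez-Signé [3] proved it when $d\ge n^{1-c}$, where $c>0$ is an absolute constant. They note that their method cannot pass degree $\sqrt n$, and they leave degree $n^{o(1)}$ open. Bradač and Janzer [5] obtained a robust version of their theorem.

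**Long cycles.** Christoph, Hunter and Sudakov [9] found a cycle of length $(1-o(1))n$ when $d=\omega(\log^3n\log\log n)$. Ma and Zhao [11] found a cycle of length $\Omega(n)$ in general, and of length $(1-d^{-1/100})n$ for large $d$. See [11] for the earlier bounds.

We obtain spanning cycles from polylogarithmic degree on, for all vertex-transitive graphs.

**Theorem 1.** *There is $n_0$ such that the following holds. Let $X$ be a connected vertex-transitive graph with $n\ge n_0$ vertices and degree $d\ge(\log n)^{400}$. Let $x_*,y_*$ be distinct vertices, lying in different classes if $X$ is bipartite. Then $X$ has a Hamilton path from $x_*$ to $y_*$. In particular, every edge of $X$ lies in a Hamilton cycle.*

The exponent is not optimised. The conjectures remain open for smaller degrees, in particular for bounded degree.

### The method

Our starting point is the weak regularity lemma of Bedert, Bucić, Kravitz, Montgomery and Müyesser [2]. Its proof observes that an almost invariant vector is almost fixed by most generators of a Cayley graph. It then discards the other generators and repeats. In [2] the surviving generators are placed in a subgroup, and this is the step that needs high density.

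We apply the same idea to the distribution of a random walk of polylogarithmic length, and we never pass to a subgroup. The resulting subgraph need not be an expander. It does, however, allow nearby vertices to be joined by well-distributed random walks (Sections 3 and 4).

We then use the absorption method [13]. The random walks build a sparse network of paths that can be switched on and off (Section 7). We cover the remaining vertices by a linear forest that approximates a doubly stochastic matrix (Sections 5 and 6). A flow in the network joins everything up (Section 8).

## 2. Notation and standard tools

Write $V=V(X)$ and $\Gamma=\operatorname{Aut}(X)$. Throughout, $n$ is large and implicit constants are absolute. Put
$$\lambda=\lceil\log_2(2n)\rceil,\quad t=\lambda^8,\quad \ell=\lambda^9,\quad p=\lambda^{-70},\quad \gamma=d^{-1/5}.$$
Then $d\ge\lambda^{390}$, so $\gamma=o(p)$.

For a matrix $A$, write $A(x,S)=\sum_{y\in S}A(x,y)$. A $V\times V$ matrix is *invariant* if $A(\sigma x,\sigma y)=A(x,y)$ for all $\sigma\in\Gamma$. An invariant stochastic matrix is doubly stochastic. A matrix is *flat* if it is doubly stochastic and all its entries are at most $2/d$. The product of a flat matrix and a doubly stochastic matrix is flat.

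The *double cover* $\tilde Y$ of a graph $Y$ on $V$ has vertex set $\tilde V=\{x^+,x^-:x\in V\}$, with edges $x^+y^-$ and $x^-y^+$ for each $xy\in E(Y)$. A symmetric matrix $A$ lifts to $\tilde A$ in the same way. If $X$ is not bipartite, then $\tilde X$ is connected. Otherwise $\tilde X$ has two components, and they separate $x^+$ from $x^-$ for every $x$. In both cases $x_*^+$ and $y_*^-$ lie in the same component.

We use the Chernoff–Hoeffding inequalities, Hall's theorem and the integral max-flow min-cut theorem. We also use two facts about nonnegative edge weights on a loopless multigraph. The weighting is a convex combination of matchings if either

- the multigraph is bipartite and all weighted degrees are at most $1$, or
- all weighted degrees are at most $2/3$.

The second fact follows from Edmonds' matching polytope theorem [10], since an odd set of size $k\ge3$ then spans weight at most $k/3\le(k-1)/2$.

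## 3. A regularity lemma and random routes

**Lemma 2.** *There are a $\Gamma$-invariant spanning subgraph $Y\subseteq X$, invariant symmetric stochastic matrices $P,Q$ supported on the edges of $Y$, and $s\in(0,1/2]$, with the following properties.*

1. *$\tilde Y$ and $\tilde X$ have the same components.*
2. *$P$ is flat, and $Q=(1-\eta)P+R$, where $R\ge0$ has all row sums equal to $\eta=O(1/\lambda)$.*
3. *Let $T=(1-s)I+s\tilde Q$ and $\phi_z=T^t(z,\cdot)/\|T^t(z,\cdot)\|_2$. Then $\|\phi_z-\phi_{z'}\|_2^2\le2\lambda^{-5}$ for every edge $zz'$ of $\tilde Y$.*

*Proof.* Each orbit $O$ of $\Gamma$ on $E(X)$ is a regular spanning subgraph, of degree $d_O$ say. Let $A_O$ be its adjacency matrix divided by $d_O$. The group $\Gamma\times\mathbb Z_2$, with $\mathbb Z_2$ swapping signs, is transitive on $\tilde V$ and on the edges of each $\tilde O$.

The components of a union of graphs $\tilde O$ therefore have equal sizes. Adding an orbit that joins two components at least doubles this size. So there is a set $\mathcal O_1$ of at most $\lambda$ orbits whose lifts together have the same components as $\tilde X$.

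Put
$$u_O=\frac{d_O}{4d}+\lambda^{-2}\,\mathbf 1[O\in\mathcal O_1],$$
so that $\sum_O u_O\le1/2$. For $c\in\prod_O[0,u_O]$, let
$$T_c=I-\sum_Oc_O(I-\tilde A_O).$$
This is a symmetric stochastic matrix with spectrum in $[0,1]$. Hence $0\le\ln\operatorname{tr}T_c^{2t+1}\le\lambda$. Choose $c$ to maximise
$$\ln\operatorname{tr}T_c^{2t+1}+2\lambda^3\sum_Oc_O. \tag{1}$$
Comparison with $c=u$ gives $\sum_O(u_O-c_O)\le1/(2\lambda^2)$. In particular $c_O>0$ for all $O\in\mathcal O_1$. Let $Y$ be the union of the orbits with $c_O>0$. Then property 1 holds.

Put $c'_O=\min(c_O,d_O/(4d))$, $s=\sum c_O$ and $s'=\sum c'_O$. Then $s'\ge1/4-1/(2\lambda^2)$ and $0\le s-s'\le1/\lambda$. So property 2 holds with
$$Q=\frac1s\sum_Oc_OA_O,\qquad P=\frac1{s'}\sum_Oc'_OA_O,\qquad \eta=1-s'/s.$$

Now $T=T_c$. The number $\kappa=T^{2t}(z,z)$ does not depend on $z$, and $\langle\phi_z,\phi_{z'}\rangle=T^{2t}(z,z')/\kappa$. Suppose that $c_O>0$ and that $zz'$ is an edge of $\tilde O$. The partial derivative of (1) in $c_O$ is nonnegative at the maximiser. Using $\operatorname{tr}T^{2t+1}\le\operatorname{tr}T^{2t}=2n\kappa$ and the transitivity on edges of $\tilde O$, we get
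$$2\lambda^3\ge(2t+1)\frac{\operatorname{tr}\big(T^{2t}(I-\tilde A_O)\big)}{\operatorname{tr}T^{2t+1}}\ge(2t+1)\big(1-\langle\phi_z,\phi_{z'}\rangle\big).$$
This gives property 3. ∎

Property 3 is in the spirit of the entropy estimates in [4], but it holds on every edge that the walk uses.

Fix $Y,P,Q,T,\kappa$ as above. Since $P$ is flat, $Y$ has degree at least $d/2$. Also $P\le2Q$. A *request* is a walk in $Y$ of length at most $\lambda^2$.

**Lemma 3.** *There is a flat matrix $K$ such that the following holds. Each request, with ends $x,y$ say, has an associated random walk in $Y$ from $x$ to $y$, called its route. The length of the route lies in $[2,2t+2]$ and has the same parity as the length of the request. Moreover:*

*(a) The probability that a vertex $v$ occurs in an interior position of the route is at most $(2t+2)(K(x,v)+K(y,v))$.*

*(b) Give requests with ends $x_i,y_i$ weights $\omega_i\ge0$, and let $b\ge\sum_i\omega_i(\mathbf 1_{x_i}+\mathbf 1_{y_i})$ pointwise. Then, for every edge $uv$ of $Y$,*
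$$\sum_i\omega_i\,\mathbb E[\text{number of traversals of }uv\text{ by route }i]=O\big(\|b\|_\infty+t\|Pb\|_\infty\big)\,Q(u,v).$$

*Proof.* The *half-loop* from $z\in\tilde V$ is the random sequence $\xi_0=z,\xi_1,\dots,\xi_t$ with law
$$\kappa^{-1}\,T(\xi_0,\xi_1)\cdots T(\xi_{t-1},\xi_t)\,T^t(\xi_t,z).$$
Its endpoint has law $\phi_z^2$. For $\tilde u,\tilde v\in\tilde V$ and $1\le j\le t$,
$$\sum_z\Pr\nolimits_z[\xi_{j-1}=\tilde u,\ \xi_j=\tilde v]=\kappa^{-1}T(\tilde u,\tilde v)\,T^{2t-1}(\tilde v,\tilde u)\le2T(\tilde u,\tilde v). \tag{2}$$
Here we used that $T^{2t-1}\le2T^{2t}$ entrywise, and that the entries of $T^{2t}$ are at most $\kappa$ by Cauchy–Schwarz.

Lift the request to a walk in $\tilde Y$. From each of its two ends take one random step according to $\tilde P$, reaching $z$ and $z'$. These vertices are at distance at most $\lambda^2+2$. The total variation distance between $\phi_z^2$ and $\phi_{z'}^2$ is therefore at most
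$$\tfrac12\|\phi_z-\phi_{z'}\|_2\,\|\phi_z+\phi_{z'}\|_2\le(\lambda^2+2)\sqrt2\,\lambda^{-5/2}\le\tfrac12.$$

Given $z,z'$, couple their half-loops so that the endpoints agree with probability at least $1/2$, and condition on agreement. This at most doubles the probability of any event concerning one half-loop. Concatenate the first $\tilde P$-step, the first half-loop, the reverse of the second half-loop, and the reverse of the second $\tilde P$-step. Delete stationary steps and project to $Y$. This is the route. Its lift has the same ends as the lifted request, so its parity is correct.

Let $K_j(x,v)$ be the probability that $\xi_j$ projects to $v$ when the half-loop starts at either lift of $x$. Each $K_j$ is invariant and stochastic. So $K=P\cdot\frac1{t+1}\sum_{j=0}^tK_j$ is flat, and (a) holds.

For (b), the two $\tilde P$-steps contribute at most $(b(u)+b(v))P(u,v)$. The total expected weight of half-loops starting at any given $z$ is at most $\|Pb\|_\infty$. By (2), the half-loops contribute $O(t\|Pb\|_\infty)Q(u,v)$. ∎

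## 4. Packing paths

To control parity we use one more matrix. If $Y$ has an odd cycle of length at most $2t+2$, let $C_0$ be such a cycle. Otherwise let $C_0$ be a single edge of $Y$. Fix an edge $c_0c_0'$ of $C_0$.

A *random copy of $C_0$ near $x$* is obtained by sampling $c$ from $P(x,\cdot)$ and applying to $C_0$ a uniformly random $\sigma\in\Gamma$ with $\sigma c_0=c$. Write the probability that this copy contains $v$ as $|V(C_0)|\,J(x,v)$. Then $J$ is $P$ times an invariant stochastic matrix, so $J$ is flat.

Let $M$ be the average of the ten matrices consisting of $P,P^2,PQ,K,J$ and their transposes. It is symmetric and flat, and each of the ten is at most $10M$ entrywise. For $\mu:V\to[0,\infty)$ and $U\subseteq V$, put
$$\|\mu\|=\|M\mu\|_\infty,\qquad \|U\|=\|\mathbf 1_U\|.$$
This quantity is monotone and subadditive. Also $|U|\le n\|U\|$.

**Lemma 4.** *Let $p\le\varepsilon\le\lambda^{-19}$. Suppose that $U_0\subseteq V$ and vertices $x_i,y_i$ $(1\le i\le m)$ satisfy*
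$$\|U_0\|\le\varepsilon,\qquad\Big\|\sum_i(\mathbf 1_{x_i}+\mathbf 1_{y_i})\Big\|\le\varepsilon. \tag{3}$$
*Let $S_i$ be random sets of at most $\ell$ vertices with $\Pr[v\in S_i]\le\ell(M(x_i,v)+M(y_i,v))$ for all $v$. Then we can choose an outcome of each $S_i$ so that $U_0,S_1,\dots,S_m$ are pairwise disjoint and their union has norm at most $\lambda^{10}\varepsilon$.*

*Proof.* Choose the sets in order. Stop if the union of $U_0$ and the chosen sets has norm greater than $10\ell\varepsilon$. Before stopping, a fresh sample of $S_i$ meets this union with probability at most $20\ell^2\varepsilon\le1/2$. Sample $S_i$ conditioned on avoiding the union.

Fix $v\in V$. Put $\zeta_i=\frac d{2\ell}M(v,S_i)\in[0,1]$, with $\zeta_i=0$ if the process has already stopped. Given the past, $\zeta_i$ has expectation at most $d\,(M^2(\mathbf 1_{x_i}+\mathbf 1_{y_i}))(v)$. These deterministic bounds sum to at most $d\varepsilon$. Since $e^\zeta\le1+2\zeta$ on $[0,1]$, we get $\mathbb E\exp(\sum_i\zeta_i)\le e^{2d\varepsilon}$. Thus
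$$\Pr\Big[\sum_iM(v,S_i)>9\ell\varepsilon\Big]\le e^{-5d\varepsilon/2}<1/n,$$
where the sum is over the sets actually chosen. By a union bound over $v$, with positive probability the norm never exceeds $10\ell\varepsilon\le\lambda^{10}\varepsilon$. ∎

**Lemma 5.** *Let $p\le\varepsilon\le\lambda^{-19}$. Consider requests with ends $x_i\ne y_i$ in $U_0$, and suppose that (3) holds.*

*(a) There are $x_i$–$y_i$ paths in $Y$ of length at least $2$ whose interiors are disjoint from each other and from $U_0$. Their union with $U_0$ has norm at most $\lambda^{10}\varepsilon$.*

*(b) Suppose also that $\varepsilon\le\lambda^{-30}$ and that all requests have odd length at most $\lambda^2-2$. Then the paths can be chosen to have odd length at least $5$, with the norm bound replaced by $\lambda^{21}\varepsilon$.*

*Proof.* For (a), apply Lemma 4 to the sets of interior vertices of the routes. Then erase closed subwalks. Note that if $C_0$ is an edge, every erased subwalk is even, so each path has the parity of its request.

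For (b), first apply Lemma 4 to random copies $C_i$ of $C_0$ near $x_i$. Let $c_ic_i'$ be the image of $c_0c_0'$. The edge $x_ic_i$ is an odd request. So is the walk $c_i',c_i,x_i$ followed by the original request. Apply (a) to all these requests, with the copies added to $U_0$ and with $\lambda^{11}\varepsilon$ in place of $\varepsilon$.

Join the resulting $x_i$–$c_i$ and $c_i'$–$y_i$ paths through $C_i$. If $C_0$ is an edge, all three pieces are odd. Otherwise the two $c_i$–$c_i'$ paths in $C_i$ have different parities, and we use the one that makes the total length odd. ∎

## 5. Rebalancing after deleting cycles

**Lemma 6.** *Let $U$ be the vertex set of a family of disjoint cycles of $Y$, with $\|U\|\le\lambda^{-10}$. Put $V'=V\setminus U$. There is a $V'\times V'$ matrix $w$ with $0\le w\le2Q$ whose row and column sums all lie in $[1-n^{-2},1]$.*

*Proof.* Orient the cycles. Let $\Pi(u,v)=1$ if $u\in U$ and $v$ is its successor, and let $\Pi(u,v)=0$ otherwise. For every $x$ we have $Q(x,U)\le10\|U\|+\eta=o(1)$. So $Q\Pi$ has row sums at most $1/4$. Since $Q\mathbf 1_{V'}=\mathbf 1-Q\Pi\mathbf 1$,
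$$\sum_{k=0}^{\lambda}(Q\Pi)^kQ\,\mathbf 1_{V'}=\mathbf 1-(Q\Pi)^{\lambda+1}\mathbf 1.$$
All entries of this vector lie in $[1-n^{-2},1]$. Transposing $(Q\Pi)^kQ$ just reverses the orientation of the cycles, so the same holds for the transposed sum.

Let $Q'$ and $N$ be the restrictions to $V'\times V'$ of $Q$ and $\sum_{k=1}^\lambda(Q\Pi)^kQ$. Then $Q'+N$ has the required row and column sums. The row and column sums of $N$ at $x$ are at most $Q(x,U)$. It remains to replace $N$ by a matrix supported on edges.

If $N(x,y)>0$, there is an odd request from $x$ to $y$ of length at most $2\lambda+1$. By Lemma 3(a), its route meets $U$ with probability at most $2\ell\|U\|\le1/2$. Condition the route on avoiding $U$, and write it as $x=v_0,\dots,v_{2j+1}=y$. Define
$$E_{xy}=\sum_{i=0}^{j}e_{v_{2i},v_{2i+1}}-\sum_{i=1}^{j}e_{v_{2i},v_{2i-1}},$$
where $e_{u,v}$ is a matrix unit. The matrix $E_{xy}$ has the same row and column sums as $e_{x,y}$. Therefore
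$$w=Q'+\sum_{x,y}N(x,y)\,\mathbb E[E_{xy}]$$
has the same row and column sums as $Q'+N$.

Apply Lemma 3(b) with weights $N(x,y)$ and $b=2Q\mathbf 1_U$. We have $\|b\|_\infty=o(1)$ and $t\|Pb\|_\infty\le20t\|U\|=o(1)$. The conditioning costs a factor of at most $2$. Hence $|w-Q'|\le o(1)\,Q'$ entrywise. ∎

## 6. Rounding to a linear forest

Call a nonnegative vector *diffuse* if its sum is at most $1$ and its entries are at most $4/d$. For a function $g$ on edges or arcs, write $g(F)=\sum_{e\in F}g(e)$ and $\langle g,w\rangle=\sum_eg(e)w(e)$.

The next lemma uses the idea of merging matchings, as in Chekuri, Vondrák and Zenklusen [7].

**Lemma 7.** *Let $w$ be a convex combination of matchings in a loopless multigraph with at most $n^2$ edges. Consider at most $n^6$ functions $g$ on the edges, each satisfying $0\le g(e)\le\sum_{v\in e}a_g(v)$ for some diffuse vector $a_g$. Then there is a matching $F$ with $g(F)=\langle g,w\rangle+O(\gamma/\lambda)$ for all these $g$.*

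*Proof.* Every edge has $g$-weight at most $8/d$, and every matching has $g$-weight at most $1$. Put $\delta=\gamma/\lambda^2$. We claim that any two matchings $F',F''$ can be merged into a matching $F$ with
$$\big|g(F)-\tfrac12(g(F')+g(F''))\big|\le3\delta\quad\text{for all }g.$$

The symmetric difference of $F'$ and $F''$ consists of disjoint paths and cycles. Delete each of its edges independently with probability $\delta$. With probability $1-o(1)$, every remaining component has $O(\lambda^2/\delta)$ edges, and the deleted edges have $g$-weight at most $4\delta$ for every $g$. Fix such an outcome.

Keep $F'\cap F''$. In each remaining component, keep either its $F'$-edges or its $F''$-edges, independently and with equal probability. The result is a matching $F$, and $\mathbb E g(F)$ is within $2\delta$ of the desired value. The squares of the $g$-weights of the components sum to $O(\lambda^2/(\delta d))$. By Hoeffding's inequality, $g(F)$ deviates from its mean by more than $\delta$ with probability at most $2\exp(-\Omega(\delta^3d/\lambda^2))=o(n^{-6})$. This proves the claim.

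By Carathéodory's theorem, $w$ is a convex combination of at most $n^2+1$ matchings. Round the coefficients down to multiples of $2^{-4\lambda}$, and give the remaining weight to the empty matching. This changes each $\langle g,w\rangle$ by at most $n^{-2}$, and it produces an average of $2^{4\lambda}$ matchings. Merge these in pairs for $4\lambda$ rounds. The total error is at most $12\lambda\delta+n^{-2}=O(\gamma/\lambda)$. ∎

A *test* is a function $g:V'\times V'\to[0,\infty)$ for which there is a diffuse vector $a$ such that either $g(x,y)\le a(x)$ for all $x,y$, or $g(x,y)\le a(y)$ for all $x,y$. A *directed linear forest* is a union of vertex-disjoint directed paths. Paths with one vertex are allowed.

**Lemma 8.** *Let $w$ be as in Lemma 6. Given at most $n^3$ tests, there is a directed linear forest $F$ spanning $V'$, whose arcs are edges of $Y$, such that $g(F)=\langle g,w\rangle+O(\gamma)$ for every given test $g$.*

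*Proof.* We first round the large entries of $w$. We then use matchings between random layers, as in [2, Section 5].

Put $w_0=\min(w,2P)$ entrywise and $w_1=w-w_0\le2R$. Let
$$\alpha(x)=1-\sum_yw_1(x,y),\qquad\beta(y)=1-\sum_xw_1(x,y).$$
Both lie in $[1/2,1]$. Row $x$ of $w_0$ has sum at most $\alpha(x)$, and column $y$ has sum at most $\beta(y)$.

Form a list $\mathcal A$ of diffuse vectors, starting with all rows and columns of $w_0$. For each given test with $g(x,y)\le a(x)$, add

- the vector $a$;
- the vector $\bar g(x)=\sum_yg(x,y)w_0(x,y)$;
- the vector $y\mapsto g(x,y)w_0(x,y)/a(x)$, for each $x$ with $a(x)>0$.

For tests of the other kind, do the same with the coordinates exchanged. Then $|\mathcal A|\le n^5$.

*Large entries.* Regard the arcs in the support of $w_1$ as edges of a multigraph on $V'$. Its weighted degrees are at most $4\eta\le2/3$. Apply Lemma 7 to the given tests and to the functions $(x,y)\mapsto a(x)/(2\alpha(x))$ and $(x,y)\mapsto a(y)/(2\beta(y))$ for $a\in\mathcal A$.

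We obtain a set $F_1$ of vertex-disjoint arcs with $g(F_1)=\langle g,w_1\rangle+o(\gamma)$. Let $V_{\rm out}$ be the set of vertices of $V'$ with no outgoing arc in $F_1$, and $V_{\rm in}$ the set with no incoming arc. For $a\in\mathcal A$,
$$\sum_{x\in V_{\rm out}}\frac{a(x)}{\alpha(x)}=\sum_x\frac{a(x)}{\alpha(x)}-\sum_x\frac{a(x)(1-\alpha(x))}{\alpha(x)}+o(\gamma)=\sum_xa(x)+o(\gamma).$$
The same holds for $V_{\rm in}$ and $\beta$.

*Layers.* Put $L=\lceil1/\gamma\rceil$. Give each component of $(V',F_1)$ an independent uniform label in $\{1,\dots,L\}$. Define
$$f_i(x)=\frac{L\,\mathbf 1[x\in V_{\rm out}\text{ has label }i]}{\alpha(x)},\qquad f'_i(y)=\frac{L\,\mathbf 1[y\in V_{\rm in}\text{ has label }i]}{\beta(y)}.$$
We can fix the labels so that
$$\Big|\langle a,f_i\rangle-\sum_xa(x)\Big|\le2\gamma,\qquad\Big|\langle a,f'_i\rangle-\sum_xa(x)\Big|\le2\gamma \tag{4}$$
for all $a\in\mathcal A$ and all $i$. Indeed, by Hoeffding's inequality each condition fails with probability at most $2\exp(-\Omega(\gamma^2d/L^2))=2\exp(-\Omega(d^{1/5}))$.

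*Small entries.* Define
$$w_2(x,y)=\frac1L\sum_{i=1}^{L-1}f_i(x)\,w_0(x,y)\,f'_{i+1}(y).$$
By (4), row $x$ of $w_2$ has sum at most $(\alpha(x)+2\gamma)/\alpha(x)\le1+4\gamma$. The same bound holds for columns. For a given test with $g(x,y)\le a(x)$, applying (4) first in $y$ and then in $x$ gives
$$\langle g,w_2\rangle=\frac1L\sum_{i<L}\sum_xf_i(x)\big(\bar g(x)+O(\gamma)a(x)\big)=\langle g,w_0\rangle+O(\gamma).$$
Tests of the other kind are symmetric.

View the support of $w_2$ as a bipartite graph between two copies of $V'$, and apply Lemma 7 to $w_2/(1+4\gamma)$. This gives a set of arcs $F_2$ with $g(F_2)=\langle g,w_0\rangle+O(\gamma)$.

In $F=F_1\cup F_2$ all in-degrees and out-degrees are at most $1$. Labels increase along $F_2$ and are constant along $F_1$, and $F_1$ has no cycle. So $F$ has no directed cycle and is the required forest. ∎

## 7. The absorber

### 7.1 Clusters

We use the sparse cover construction of Awerbuch and Peleg [1]. Let $B(z,j)$ denote the ball of radius $j$ about $z$ in $\tilde Y$.

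**Lemma 9.** *There is a family of at most $2n$ subsets of $\tilde V$, called clusters, with the following properties.*

- *Any two vertices of a cluster are at distance at most $9\lambda$ in $\tilde Y$.*
- *Each cluster has size at least $d/2$, and each vertex lies in at most $2\lambda$ clusters.*
- *For every $z\in\tilde V$, some cluster $h(z)$ contains $B(z,2)$.*

*Proof.* Work in phases. At the start of a phase, let $A$ be the set of vertices at which $h$ is not yet defined. While $A$ is nonempty, pick $z\in A$ and the least $j\ge0$ with
$$|B(z,4j+4)\cap A|\le2\,|B(z,4j)\cap A|.$$
Then $j\le\lambda$. Put $C=B(z,4j)\cap A$. Create the cluster $\bigcup_{z'\in C}B(z',2)$, and let it be $h(z')$ for all $z'\in C$. Remove $B(z,4j+4)$ from $A$.

Different sets $C$ in one phase are at distance more than $4$, so the clusters of that phase are disjoint. Each phase defines $h$ on at least half of the remaining vertices. Hence there are at most $\lambda+1$ phases. ∎

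If $zz'$ is an edge of $\tilde Y$, then
$$B(z,1)\subseteq h(z)\cap h(z'),\quad\text{and so}\quad|h(z)\cap h(z')|\ge d/2. \tag{5}$$

### 7.2 Sites

Form a set $W\subseteq\tilde V$ of *sites* as follows. Independently for each $v\in V\setminus\{x_*,y_*\}$, include $v^+$ with probability $p$, include $v^-$ with probability $p$, and include neither otherwise. These three outcomes are exclusive. Let $W_0$ be the projection of $W$ to $V$. By Chernoff's inequality we can fix $W$ so that

- **(W1)** $\|W_0\|\le3p$;
- **(W2)** $\tilde P(z,W)\ge p/2$ for every $z\in\tilde V$;
- **(W3)** $|W\cap D\cap D'|\ge p|D\cap D'|/2$ for all clusters $D,D'$ with $|D\cap D'|\ge d/2$.

For each cluster $D$, identify $W\cap D$ with $\mathbb Z_k$, where $k=|W\cap D|$. Let $H_D$ be the graph joining $i$ to $i+2^j$ whenever $1\le2^j<k$. For $S\subseteq\mathbb Z_k$ and $a\in\mathbb Z_k$, the binary expansion of $a$ gives
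$$|(S+a)\setminus S|\le\sum_j|(S+2^j)\setminus S|\le e_{H_D}(S,\mathbb Z_k\setminus S).$$
Averaging over $a$ yields
$$e_{H_D}(S,\mathbb Z_k\setminus S)\ge\tfrac12\min(|S|,k-|S|). \tag{6}$$

Let $H$ be the multigraph on $W$ formed by all the $H_D$, with edges counted with multiplicity. Its maximum degree is at most $4\lambda^2$. Each $H_D$ is connected. By (5) and (W3), the clusters $h(z)$ and $h(z')$ share a site whenever $z$ and $z'$ are adjacent. Consequently, **the components of $H$ are the intersections of $W$ with the components of $\tilde Y$.**

### 7.3 Nodes and wires

Put $r=\lambda^4$. At each site create $r$ abstract *nodes*, and call one of them the *terminal node*. An ordered pair of distinct nodes is *admissible* if their sites are equal or adjacent in $H$.

**Lemma 10.** *There is a set $U\subseteq V\setminus\{x_*,y_*\}$ with $\|U\|\le\lambda^{-17}$, containing vertices $\mathrm{in}(\nu)$ and $\mathrm{out}(\nu)$ for each node $\nu$. These vertices, called ports, are all distinct and have the following properties.*

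1. *The terminal node $\nu$ at a site $a^+$ has $\mathrm{out}(\nu)=a$. The terminal node $\nu$ at a site $a^-$ has $\mathrm{in}(\nu)=a$.*
2. *Let $\mathcal I$ be any set of admissible pairs. Then $Y$ contains an $\mathrm{in}(\nu)$–$\mathrm{out}(\nu)$ path for every node $\nu$, and an $\mathrm{out}(\nu)$–$\mathrm{in}(\nu')$ path for every $(\nu,\nu')\in\mathcal I$, such that the interiors of these paths partition the non-port vertices of $U$.*

*Proof.* *Ports.* The ports in property 1 are prescribed. At a site $a^+$, sample the other in-ports from $P(a,\cdot)$ and the other out-ports from $P^2(a,\cdot)$. At a site $a^-$, exchange these two distributions.

Apply Lemma 4 to these random singletons, with $x_i=y_i=a$, $U_0=W_0\cup\{x_*,y_*\}$ and $\varepsilon=\lambda^5p$. We obtain distinct ports which, together with $x_*,y_*$, have norm at most $\lambda^{15}p$. For a node $\nu$ at a site $z$, both $\mathrm{out}(\nu)^+$ and $\mathrm{in}(\nu)^-$ lie in $B(z,2)$. In the next two steps, $U_0$ consists of $x_*,y_*$ and all vertices chosen so far.

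*Wires.* For each admissible pair $(\nu,\nu')$, there is an odd request from $\mathrm{out}(\nu)$ to $\mathrm{in}(\nu')$ of length at most $9\lambda+4$. Each port is an end of $O(\lambda^6)$ such requests. Apply Lemma 5(b) with $\varepsilon=\lambda^{22}p$. For each admissible pair this gives a path of odd length at least $5$, called its *wire*. The total norm is now at most $\lambda^{43}p$.

*Links.* We make the wires optional, using a variant of the ladder absorbers in [12, 3]. The interior of a wire has an even number of vertices, at least four. Split it into consecutive *blocks* of four or six vertices, and number each block along the wire. We will add paths, called *links* and written $\sim$, as in this table.

| Block size | Links | Entry, exit | Off state | On state |
|---|---|---|---|---|
| 4 | $1\sim4$ | $2,\ 3$ | $(2,1\sim4,3)$ | $(2,3)$ and $(1\sim4)$ |
| 6 | $1\sim6,\ 2\sim4$ | $3,\ 5$ | $(3,4\sim2,1\sim6,5)$ | $(3,2\sim4,5)$ and $(1\sim6)$ |

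In the last two columns, commas denote edges of the wire. The off state is a path from entry to exit. The on state consists of such a path and a disjoint path from the first vertex of the block to the last. Both states cover exactly the block and its links.

For each node $\nu$, list the blocks of all wires starting at $\mathrm{out}(\nu)$, wire by wire and in order along each wire. Add further links from $\mathrm{in}(\nu)$ to the first entry, from each exit to the next entry, and from the last exit to $\mathrm{out}(\nu)$.

The ends of every link are at distance $O(\lambda)$ in $Y$. For links leaving the last block of a wire, this uses the fact that the two ends of the wire are at distance $O(\lambda)$. Each vertex is an end of at most one link. So Lemma 5(a), with $\varepsilon=\lambda^{43}p$, provides all the links. Let $U$ be the set of vertices of the wires and links. Then $\|U\|\le\lambda^{53}p=\lambda^{-17}$.

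Given $\mathcal I$, put the blocks of the wires indexed by $\mathcal I$ in the on state, and all other blocks in the off state. For each node $\nu$, the entry-to-exit paths and the further links form an $\mathrm{in}(\nu)$–$\mathrm{out}(\nu)$ path. On each wire indexed by $\mathcal I$, the first-to-last paths and the wire edges outside the blocks form a path between the two ports. These paths satisfy property 2. ∎

## 8. Proof of Theorem 1

Take $U$ from Lemma 10 and put $V'=V\setminus U$. Arrange the nodes at each site in a cyclic order, and let $\mathcal I$ consist of the consecutive pairs. Lemma 10 then shows that $U$ is the vertex set of a family of disjoint cycles of $Y$. So Lemma 6 gives a matrix $w$.

### Step 1: A linear forest on the remaining vertices

For an ordered pair of clusters, let
$$E_{D,D'}=\{(x,y)\in V'\times V':\ xy\in E(Y),\ h(x^+)=D,\ h(y^-)=D'\}.$$
If $(x,y)\in E_{D,D'}$, then (5) gives $x^+\in D\cap D'$ and $|D\cap D'|\ge d/2$. So the indicator of each nonempty $E_{D,D'}$, divided by $|D\cap D'|$, is a test. We also use the tests $(x,y)\mapsto P(v,x)$ and $(x,y)\mapsto P(v,y)$ for all $v\in V$.

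Apply Lemma 8 to these tests. Choose $z_*\in V'\setminus\{x_*,y_*\}$, and delete the at most six arcs incident with $x_*,y_*,z_*$. This changes each test by $O(1/d)$. Call the resulting forest $F$. By (W3) and $\gamma=o(p)$,
$$\big||F\cap E_{D,D'}|-w(E_{D,D'})\big|\le|W\cap D\cap D'|\quad\text{for all }D,D'. \tag{7}$$

Let $F^*$ be $F$ together with the artificial arc $(x_*,y_*)$. Record the ends of its paths in the set
$$Z=\{x^+:x\in V'\text{ has no outgoing arc in }F^*\}\cup\{y^-:y\in V'\text{ has no incoming arc in }F^*\}.$$
The tests involving $P$, together with the row and column sums of $w$, give $\tilde P(z,Z)=O(\gamma)\le p/2$ for every $z\in\tilde V$.

By (W2), each $Z'\subseteq Z$ sends $\tilde P$-weight at least $p|Z'|/2$ to $W$. Each site receives at most $p/2$ of it. By Hall's theorem there is an injection $\tau:Z\to W$ with $\tau(z)$ adjacent to $z$ in $\tilde Y$.

For each path of $F^*$, from $y$ to $x$ say, draw a *forced arc* from the site $\tau(y^-)=a^+$ to the site $\tau(x^+)=b^-$. It represents the path $a,y,\dots,x,b$, which runs from the out-port of one terminal node to the in-port of another. Each site meets at most one forced arc.

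Put $\operatorname{sgn}(v^\pm)=\pm1$. For $S\subseteq W$, the number of forced arcs entering $S$ minus the number leaving $S$ is
$$\Delta(S)=\sum_{z\in Z}\operatorname{sgn}(z)\,\mathbf 1_S(\tau(z)).$$

### Step 2: The cut condition

We claim that
$$|\Delta(S)|\le9\lambda\,e_H(S,W\setminus S)\quad\text{for every }S\subseteq W. \tag{8}$$

For each cluster $D$, let $f(D)\in\{0,1\}$ be a majority value of $\mathbf 1_S$ on $W\cap D$. Call a pair $(z,D)$ *exceptional* if $z\in W\cap D$ and $\mathbf 1_S(z)\ne f(D)$. Let $m$ be the number of exceptional pairs. By (6),
$$m\le2e_H(S,W\setminus S).$$

Put $\psi(z)=f(h(z))$. Since $\tau$ is injective and $\tau(z)\in h(z)$,
$$\Big|\Delta(S)-\sum_{z\in Z}\operatorname{sgn}(z)\psi(z)\Big|\le m. \tag{9}$$
By the definition of $Z$,
$$\sum_{z\in Z}\operatorname{sgn}(z)\psi(z)=\sum_{x\in V'}\big(\psi(x^+)-\psi(x^-)\big)-\sum_{(x,y)\in F^*}\big(\psi(x^+)-\psi(y^-)\big).$$
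The row and column sums of $w$ lie in $[1-n^{-2},1]$. So the first sum on the right is within $2/n$ of $\sum_{x,y}w(x,y)(\psi(x^+)-\psi(y^-))$.

Group the arcs by the sets $E_{D,D'}$ and apply (7). Writing $\theta=|\psi(x_*^+)-\psi(y_*^-)|$ for the contribution of the artificial arc, we obtain
$$\Big|\sum_{z\in Z}\operatorname{sgn}(z)\psi(z)\Big|\le\sum_{(D,D'):\,f(D)\ne f(D')}|W\cap D\cap D'|+\theta+\frac2n.$$
A site counted for $(D,D')$ forms an exceptional pair with one of $D,D'$. Each site lies in at most $2\lambda$ clusters, so the sum on the right is at most $4\lambda m$. With (9), this gives
$$|\Delta(S)|\le(8\lambda+2)\,e_H(S,W\setminus S)+\theta+2/n.$$

This proves (8) when $e_H(S,W\setminus S)\ge1$. Otherwise $S$ is a union of components of $H$, so $\psi$ is constant on each component of $\tilde Y$. The vertices $x_*^+$ and $y_*^-$ lie in the same component, so $\theta=0$. The integer $\Delta(S)$ then has absolute value at most $2/n$, and hence is zero. This completes the proof of (8).

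### Step 3: An Euler tour of the sites

By (8) and the max-flow min-cut theorem, $H$ carries an integer flow with at most $9\lambda$ units on each edge and with net outflow $\Delta(\{z\})$ at each site $z$. Form a directed multigraph on $W$ from

- the forced arcs;
- one arc for each unit of flow along an edge of $H$;
- two opposite arcs for each edge of $H$.

At every site the in-degree equals the out-degree. This common value lies between $1$ and $1+4\lambda^2(9\lambda+1)\le r$.

The multigraph is connected. This is clear if $H$ is connected. Otherwise $H$ has two components, and the forced arc of the one-vertex path $z_*$ joins them, because $z_*^+$ and $z_*^-$ lie in different components of $\tilde Y$. So the multigraph has a directed Euler tour.

At each site, distribute the $r$ nodes among the visits of the tour, giving each visit a nonempty ordered list. If a forced arc leaves the site, put the terminal node last in the visit that precedes this arc. If a forced arc enters the site, put the terminal node first in the visit that follows it. This is possible because each site meets at most one forced arc.

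The tour now gives a cyclic ordering of all the nodes. Each consecutive pair either is the pair of terminal nodes across a forced arc, or is admissible. Let $\mathcal I$ consist of the consecutive pairs that do not come from forced arcs, and take the paths given by Lemma 10. Across each forced arc, use the path that it represents.

These paths form a single cycle. It covers $U$ by Lemma 10, and it covers $V'$ because $F^*$ is spanning. It contains the artificial edge $x_*y_*$, and all its other edges lie in $Y\subseteq X$. Deleting the artificial edge leaves a Hamilton path of $X$ from $x_*$ to $y_*$.

If $x_*y_*$ is an edge of $X$, adding it to this path gives a Hamilton cycle through that edge. ∎
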